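\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\xx}{\mathbf x}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Scattering in the Critical Sobolev Space for the Quintic Wave Equation on $\Rm^2$ and the Cubic Wave Equation on $\Rm^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

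\begin{abstract}
We study the defocusing wave equations
\[
 \partial_t^2u-\Delta u=-u^5\quad\hbox{on }\Rm^2,\qquad\qquad \partial_t^2u-\Delta u=-u^3\quad\hbox{on }\Rm^3 .
\]
We prove that all initial data in the critical space $\dot H^{1/2}\times\dot H^{-1/2}$ generate global solutions that scatter, with a space-time bound depending only on the norm of the data. We assume no symmetry, smallness, decay or a priori bound. The proof rests on two linear estimates in norms controlled by the energy flux through light cones.
\end{abstract}

\section{Introduction}

\paragraph{The conformal wave equation:} We are interested in real-valued solutions of
\begin{equation}\label{CP}
 \left\{\begin{array}{l}\partial_t^2u-\Delta u=-|u|^{p-1}u,\quad (t,x)\in\Rm\times\Rm^n;\\
 u|_{t=0}=u_0;\\ \partial_tu|_{t=0}=u_1;\end{array}\right.\qquad p=\frac{n+3}{n-1},
\end{equation}
in dimensions $n=2$ ($p=5$) and $n=3$ ($p=3$). With $\rho=(n-1)/2$, the dilation
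\begin{equation}\label{dilation}
 u^\lambda(t,x)=\lambda^{-\rho}u(t/\lambda,x/\lambda)
\end{equation}
preserves both the equation and the norm of the data in
\[
 \HH=\dot H^{1/2}\times\dot H^{-1/2}(\Rm^n).
\]
The problem is locally well-posed in $\HH$, and small solutions scatter \cite{LS}. It has been conjectured that all data in $\HH$ lead to global, scattering solutions; see for instance \cite{D3}. The difficulty is that the energy lies half a derivative above $\HH$, and no known conserved quantity controls the $\HH$ norm.

\paragraph{Previous results in dimension two:} Large solutions are known to scatter when the data have finite conformal energy \cite{GV1}. Shen and Staffilani \cite[Theorem 6.1]{SS} used a Morawetz inequality on the hyperbolic plane to prove scattering for radial data satisfying
\begin{equation}\label{SScond}
 |\nabla u_0|,\ |u_1|\le A(1+|x|)^{-3/2-\eps},\qquad |u_0|\le A(1+|x|)^{-1/2-\eps},\qquad \eps>0.
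\end{equation}
Later work on finite energy solutions in the plane includes Wei--Yang \cite{WY} and Li--Shen--Wei \cite{LSW}. We know of no earlier large data result in the whole of $\HH$ when $n=2$, even under radial symmetry.

\paragraph{Previous results in higher dimensions:} For general data on $\Rm^3$, global well-posedness in $H^s\times H^{s-1}$ was proved for $s>3/4$ by Kenig--Ponce--Vega \cite{KPV} (see also \cite{BC}) and for $s>13/18$ by Roy \cite{Roy}. For radial data, Dodson reached $s>1/2$ in \cite{D1} and then proved the conjecture, for $n=3$ in \cite{D2} and for $n\ge4$ in \cite{D4}. Du and Liu \cite{DL} recently extended the radial theory to inverse-square potentials. These critical results rely on space-time estimates that are special to radial functions. For Schr\"odinger equations there are recent non-radial results at every regularity strictly above the critical one; see \cite{Wang} and its references.

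\paragraph{Goal of this paper:} We prove the conjecture for $n=2,3$. The argument has four parts.
\begin{itemize}
\item The energy $E$ of a solution $v$ bounds the integral of $|v|^{p+1}$ over \emph{every} light cone. We show that this alone makes $|v|^{p-1}$ a small potential, globally in time, for waves of frequency much larger than $E$.
\item The low frequencies also generate high frequencies. By means of a logarithmic inequality on light cones we show that the part so generated is analytic, with a radius that does not shrink in time.
\item It follows that, after rescaling, a small energy below frequency $N$ is almost conserved for a time $e^{cN}$. This is just enough at the critical regularity, because a square summable sequence satisfies $\liminf_{j\to\infty} jc_j^2=0$.
\item Since global existence holds for all data in $\HH$, conformal invariance turns it into scattering. A compactness argument then makes the bound uniform.
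\end{itemize}

\paragraph{Main Results} Write $u[t]=(u(t),\partial_tu(t))$. A \emph{free wave} is a solution $\phi$ of the linear wave equation with $\|\phi\|_\HH:=\|\phi[0]\|_\HH<\infty$.

\begin{theorem}\label{main}
Let $(n,p)=(2,5)$ or $(3,3)$.
\begin{itemize}
\item[(I)] For every $(u_0,u_1)\in\HH$ the solution $u$ of \eqref{CP} is global. For each $A>0$ there is $C(A)<\infty$ such that $\|(u_0,u_1)\|_\HH\le A$ implies
\[
 \|u\|_{L^{p+1}(\Rm\times\Rm^n)}+\sup_{t\in\Rm}\|u[t]\|_\HH\le C(A).
\]
\item[(II)] There are free waves $\phi^\pm$ such that $\|u[t]-\phi^\pm[t]\|_\HH\to0$ as $t\to\pm\infty$.
\item[(III)] The maps $(u_0,u_1)\mapsto\phi^\pm[0]$ are bijections of $\HH$. They and their inverses are Lipschitz on bounded sets.
\end{itemize}
\end{theorem}

\begin{remark}
Since $L^{4/3}(\Rm^2)\hookrightarrow\dot H^{-1/2}(\Rm^2)$, data obeying \eqref{SScond} have $\HH$ norm at most $C_\eps A$. Thus Theorem \ref{main} contains the main theorem of \cite{SS}, with the radial assumption and the pointwise bounds both removed. The exponent $1/2$ cannot be lowered, as the problem is ill-posed in $H^s\times H^{s-1}$ for $0<s<1/2$ \cite{CCT}.
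\end{remark}

\begin{remark}
Our proof gives no explicit formula for $C(A)$. It uses that the nonlinearity is a polynomial and that $2/(n+1)\ge1/2$, so it does not cover $n\ge4$.
\end{remark}

\begin{remark}
Several techniques are borrowed. Almost conservation of a truncated energy goes back to \cite{Bo,CKSTT}. It was combined with long-time Strichartz estimates for radial waves in \cite{D1}. Frequency envelopes are from \cite{Tao}. Both linear estimates use analytic interpolation in the manner of Stein and Strichartz \cite{Stein,Str}. The first is related to the Mizohata--Takeuchi type inequalities with exponent $(n+1)/2$ in \cite{CIW}. The second resembles the inequality of \cite{BrG} and uses the level set proof of improved Sobolev inequalities, as in \cite{Le}. Solving for the high modes in terms of the low ones is familiar from dissipative equations \cite{FMT}. For the conformal approach to scattering see \cite{BSZ}, and for uniform bounds through profiles see \cite{BG,D2}.
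\end{remark}

\paragraph{Structure of this paper:} Section 2 collects the local theory, the norms on cones and a conformal transformation. The two linear estimates occupy Sections 3 and 4. Global existence is proved in Section 5, and the rest of Theorem \ref{main} in Section 6.

\section{Preliminary Results}

Throughout, $n\in\{2,3\}$, $F(u)=u^p$, $\Box=\partial_t^2-\Delta$, $\la s\ra=(1+|s|^2)^{1/2}$ and
\[
 q=p+1=\frac{n+1}{\rho},\qquad q'=\frac qp,\qquad \theta=\frac2{n+1}=\frac{p-1}q=1-\frac2q\ge\frac12 .
\]
We write $A\lesssim B$ for $A\le CB$, and $\|\cdot\|_r$ for the $L^r$ norm in all the variables of a function. Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. For $M\in2^{\mathbb Z}$ define the spatial multipliers $P_{\le M}=\chi(D/M)$, $P_{>M}=1-P_{\le M}$ and $P_M=P_{\le M}-P_{\le M/2}$. We abbreviate $u_M=P_Mu$, and so on.

\subsection{Strichartz Estimates and Local Theory}

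Let $\Box^{-1}G(t)=\int_{-\infty}^t|D|^{-1}\sin((t-s)|D|)G(s)\,ds$. The Strichartz estimates \cite{Str,GV2,LS} state that, for free waves $\phi$ and $G\in L^{q'}(\Rm^{1+n})$,
\begin{equation}\label{strichartz}
 \|\phi\|_q\lesssim\|\phi\|_\HH,\qquad \|\Box^{-1}G\|_q+\sup_t\|(\Box^{-1}G)[t]\|_\HH\lesssim\|G\|_{q'}.
\end{equation}
If $m\in C_c^\infty(\Rm^n\setminus0)$ is radial, stationary phase shows that the kernel of $U(t)=e^{\pm it|D|}m(D)$ obeys
\begin{equation}\label{kernel}
 |U(t,x)|\lesssim\la t\ra^{-\rho}\la |t|-|x|\ra^{-10}.
\end{equation}

A solution of \eqref{CP} is a function with $u[t]$ continuous in $\HH$, which lies in $L^q(J\times\Rm^n)$ for compact time intervals $J$ and satisfies Duhamel's formula. We recall the standard consequences of \eqref{strichartz}, see \cite{LS}. Data in $\HH$ have a unique solution on a maximal interval $(-T_-,T_+)$. If $u\in L^q([0,T_+)\times\Rm^n)$, then $T_+=\infty$ and $u$ scatters forward in time.

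\begin{lemma}[Perturbation theory]\label{perturb}
Let $\OO\subset\Rm^{1+n}$ be measurable and let $u,w\in L^q(\Rm^{1+n})$ satisfy
\[
 u=\phi-\Box^{-1}(\one_\OO F(u)),\qquad w=\phi+r-\Box^{-1}(\one_\OO F(w)),\qquad \|w\|_q\le A.
\]
If $\|r\|_q$ is small in terms of $A$, then $\|u-w\|_q\lesssim_A\|r\|_q$.
\end{lemma}
\begin{proof}
Let $z(t)=\|u-w\|_{L^q((-\infty,t)\times\Rm^n)}$. Divide $\Rm$ into $O_A(1)$ intervals $(t_j,t_{j+1})$ on which $w$ is small in $L^q$. On such an interval \eqref{strichartz} gives $z(t)\le\|r\|_q+CA^{p-1}z(t_j)+\frac12z(t)+Cz(t)^p$. Now use continuity and induction on $j$, starting from $z(-\infty)=0$.
\end{proof}

\subsection{Norms on Light Cones}

A \emph{cone} $\Gamma$ is the graph $t=\gamma(x)$ of a function $\gamma(x)=t_0\pm|x-x_0|$. It is \emph{backward} if the sign is $-$. We regard $f|_\Gamma=f(\gamma(x),x)$ as a function on $\Rm^n$ and put $s_\Gamma=t-\gamma(x)$.

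\begin{definition}
For Borel functions on $\Rm^{1+n}$ (of class $C^1$ in the last case) let
\[
 \|f\|_X=\sup_{\Gamma}\big\|f|_\Gamma\big\|_q,\qquad
 \|f\|_{B^r}=\sup_{\Gamma\ \rm backward}\big\|f|_\Gamma\big\|_r,\qquad
 \|f\|_\FF=\sup_{\Gamma\ \rm backward}\big\|\nabla(f|_\Gamma)\big\|_2 .
\]
\end{definition}
Functions on $[0,T]\times\Rm^n$ are extended by zero in all norms without derivatives. The norms above are translation invariant, so convolution with a finite measure is bounded on them. Integrating over the time translates of $\Gamma$ gives
\begin{equation}\label{layer}
 \iint\la Ms_\Gamma\ra^{-2}|f|^q\,dx\,dt\lesssim M^{-1}\|f\|_X^q.
\end{equation}
Conversely, if $f$ has spatial Fourier support in $|\xi|\lesssim M$ and $1\le r<\infty$, then
\begin{equation}\label{trace}
 \big\|f|_\Gamma\big\|_r^r\lesssim M\|f\|_r^r .
\end{equation}
Indeed $|f|^r\lesssim M^n\la Mx\ra^{-10}*_x|f|^r$, the time slices of $\Gamma$ are spheres, and the integral of $M^n\la Mx\ra^{-10}$ over any sphere is $O(M)$.

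For $\zeta\in\{0,1\}$ we define the energy, and the energy together with its flux, by
\begin{align*}
 E_\zeta(v;t)&=\int\Big(\frac12|\nabla_{t,x}v|^2+\frac\zeta q|v|^q\Big)dx,\\
 \EE_\zeta(v;T)&=\sup_{0\le t\le T}E_\zeta(v;t)+\sup_\Gamma\int_{0<\gamma(x)<T}\Big(\frac12\big|\nabla(v|_\Gamma)\big|^2+\frac\zeta q\big|v|_\Gamma\big|^q\Big)dx .
\end{align*}

\begin{lemma}[Energy flux]\label{flux}
Let $v\in C([0,T];L^q)$ have bounded spatial Fourier support, with $\nabla_{t,x}v\in C([0,T];L^2)$ and $\Box v+\zeta F(v)=e\in L^1_tL^2_x$. If $\zeta=0$, $v$ may be complex. Then $\EE_\zeta(v;\cdot)$ is continuous and
\[
 \EE_\zeta(v;T)\le2E_\zeta(v;0)+2\sup_\Omega\Big|\iint_\Omega e\,\partial_t\bar v\,dx\,dt\Big|,
\]
where $\Omega$ runs over the parts of $[0,T]\times\Rm^n$ lying below a cone or below a plane $t=\rm const$.
\end{lemma}
\begin{proof}
Continuity follows from \eqref{trace}. For a $1$-Lipschitz function $\gamma:\Rm^n\to[0,T]$, multiply the equation by $\partial_t\bar v$ and integrate over $0<t<\gamma(x)$. The result is
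\[
 \int\Big(\frac12|\nabla v+v_t\nabla\gamma|^2+\frac{1-|\nabla\gamma|^2}2|v_t|^2+\frac\zeta q|v|^q\Big)\Big|_{t=\gamma(x)}dx
 =E_\zeta(v;0)+{\rm Re}\iint_{0<t<\gamma}e\,\partial_t\bar v .
\]
Take for $\gamma$ a constant, or a cone truncated at the heights $0$ and $T$.
\end{proof}

\subsection{A Conformal Transformation}

We use null coordinates $\xx=(\alpha,\beta,y)$, with $\alpha=t-x_1$, $\beta=t+x_1$ and $y=(x_2,\dots,x_n)$, so that $\Box=4\partial_\alpha\partial_\beta-\Delta_y$. Put
\begin{equation}\label{defK}
 s(\xx,\xx')=\beta-\beta'-\frac{|y-y'|^2}{\alpha-\alpha'},\qquad
 \KK_gG(\xx)=\int_{\alpha'<\alpha}(\alpha-\alpha')^{-\rho}g\big(s(\xx,\xx')\big)G(\xx')\,d\xx'.
\end{equation}
Up to one ray, the backward cone with vertex $\xx$ is $\{\xx':\alpha'<\alpha,\ s(\xx,\xx')=0\}$. The formulas of Poisson and Kirchhoff say that $\Box^{-1}=\KK_{g_0}$, where $g_0$ is a positive multiple of $s_+^{-1/2}$ if $n=2$ and of $\delta(s)$ if $n=3$.

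Let $\OO$ be one of the half-spaces $\{\pm\alpha>0\}$. The map
\[
 \kappa(\alpha,\beta,y)=(\alpha^*,\beta^*,y^*)=\Big(-\frac1\alpha,\ \beta-\frac{|y|^2}\alpha,\ \frac y\alpha\Big)
\]
sends $\OO$ onto the other one. Define $f^*(\kappa\xx)=|\alpha|^\rho f(\xx)$ and $G^\sharp(\kappa\xx)=|\alpha|^{\rho+2}G(\xx)$ for $\xx\in\OO$, and extend both by zero.

\begin{lemma}\label{conformal}
\begin{itemize}
\item[(a)] The map $\kappa$ preserves $s(\xx,\xx')$ and the order of $\alpha,\alpha'$. It carries $|f|^qd\alpha\,dy$ and $|G|^{q'}d\alpha\,dy$ to the same expressions in $f^*$ and $G^\sharp$. It also preserves the space-time norms $\|f\|_q$ and $\|G\|_{q'}$.
\item[(b)] $F(f^*)=F(f)^\sharp$. If $G$ vanishes outside $\OO$, then $(\KK_gG)^*=\KK_g(G^\sharp)$ on $\kappa\OO$. In particular this holds for $\Box^{-1}$.
\item[(c)] If $\phi$ is a free wave, then $\phi^*$ agrees on $\kappa\OO$ with a free wave of the same norm.
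\end{itemize}
\end{lemma}
\begin{proof}
We have $\alpha^*-\alpha'^*=(\alpha-\alpha')/(\alpha\alpha')$, $d\alpha^*dy^*=|\alpha|^{-n-1}d\alpha\,dy$ and
\[
 \frac{|y^*-y'^*|^2}{\alpha^*-\alpha'^*}=\frac{|y-y'|^2}{\alpha-\alpha'}-\frac{|y|^2}\alpha+\frac{|y'|^2}{\alpha'} .
\]
Together with $\rho q=(\rho+2)q'=2\rho+2=n+1$ and $p\rho=\rho+2$, this gives (a) and (b).

For (c), write $\phi=\int e^{ik\beta}\phi_k(\alpha,y)\,dk$, where $4ik\partial_\alpha\phi_k=\Delta_y\phi_k$. If $\eta$ is dual to $y$, the measure $d\xi/|\xi|$ on the frequency cone is a multiple of $dk\,d\eta/|k|$. Hence free waves correspond exactly to the families of Schr\"odinger solutions for which
\[
 \|\phi\|_\HH^2=c\int|k|\,\|\phi_k(\alpha)\|_{L^2_y}^2\,dk
\]
is finite. The family attached to $\phi^*$ is $\phi_k^*(\alpha^*,y^*)=|\alpha|^\rho e^{ik|y|^2/\alpha}\phi_k(\alpha,y)$. This is the pseudoconformal transform of $\phi_k$, which solves the same equation and has the same $L^2_y$ norm. The computation is valid for data with smooth Fourier transforms compactly supported away from the $\xi_1$-axis. It extends by density, using \eqref{strichartz} and (a).
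\end{proof}

\section{Weighted Strichartz Estimates}

The weights in this section are controlled only through their integrals on cones.

\begin{definition}
Let $\nu=(p-1)/2$ and $\|f\|_Z=\sup\{\||g|^\nu f\|_2:\|g\|_X\le1\}$. For $M>0$ set
\begin{align*}
 \|g\|_{W_M}&=\inf\big\{\|g_1\|_q+M^{-1/q}\|g_2\|_X:\ |g|\le|g_1|+|g_2|\ \hbox{a.e.}\big\},\\
 \|f\|_{S_M}&=\|f\|_q+M^{\theta/2}\|f\|_Z,\qquad\quad \|G\|_{S_M'}=\sup\big\{\|Gf\|_1:\|f\|_{S_M}\le1\big\}.
\end{align*}
\end{definition}
These norms are translation invariant and monotone in the absolute value of the function. As $M$ grows, the $S_M$ norm increases while the $W_M$ and $S_M'$ norms decrease. Comparable values of $M$ give comparable norms. Since $\nu/q=\theta/2=1/2-1/q$, H\"older's inequality gives
\begin{equation}\label{equiv}
 \|f\|_{S_M}\simeq\sup\big\{\||g|^\nu f\|_2:\|g\|_{W_M}\le1\big\},
\end{equation}
and therefore
\begin{equation}\label{holder}
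 \|f_1f_2\,g_1\cdots g_{p-1}\|_1\lesssim\|f_1\|_{S_M}\|f_2\|_{S_M}\prod_{j=1}^{p-1}\|g_j\|_{W_M}.
\end{equation}
From \eqref{trace}, and from H\"older's inequality with \eqref{layer}, we obtain respectively
\begin{align}
 \|P_Mf\|_{W_L}&\lesssim(M/L)^{1/q}\|f\|_q,\label{lowW}\\
 \|\la Ls_\Gamma\ra^{-10}f\|_{S_L}&\lesssim L^{-1/q}\|f\|_X.\label{nearS}
\end{align}

\begin{theorem}\label{weighted}
Let $\Box\phi=G\in L^{q'}$ on $[0,T]\times\Rm^n$ and $\phi[0]\in\HH$. Then, with constants independent of $T$ and $M$,
\begin{align}
 \|\phi_M\|_{S_M}+M^{-1}\|\partial_t\phi_M\|_{S_M}&\lesssim\|\phi_M[0]\|_\HH+\|G_M\|_{S_M'},\label{w1}\\
 \|\phi_{>1/2}\|_{S_1}&\lesssim\|\phi[0]\|_\HH+\|G\|_{S_1'}.\label{w2}
\end{align}
\end{theorem}
\begin{proof}
The dilation \eqref{dilation} with $\lambda=M$ reduces \eqref{w1} to $M=1$. Let $U$ be as in \eqref{kernel} and $\mathcal RG(t)=\int_0^\infty U(s)G(t-s)\,ds$. We claim that
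\begin{equation}\label{twoweight}
 \big\||g_1|^\nu\,\mathcal R(|g_2|^\nu f)\big\|_2\lesssim\|f\|_2\qquad\hbox{if }\ \|g_1\|_{W_1},\|g_2\|_{W_1}\le1 .
\end{equation}
We may assume that $g_1,g_2$ are simple functions. For $\eps>0$ and $0\le{\rm Re}\,z\le\rho+1=1/\theta$, let $\mathcal R_z$ be the space-time multiplier $m(\xi)(\eps+i(\tau\mp|\xi|))^{-z}$. For ${\rm Re}\,z>0$ its kernel is $t_+^{z-1}e^{-\eps t}U(t,x)/\Gamma(z)$. Consider the analytic family $|g_1|^{\nu z}\mathcal R_z|g_2|^{\nu z}$.

When ${\rm Re}\,z=0$, its norm on $L^2$ is $O(e^{C|z|})$ by Plancherel's theorem. When ${\rm Re}\,z=1/\theta$, we have $\nu\,{\rm Re}\,z=q/2$, so by \eqref{kernel} its kernel is at most
\[
 Ce^{C|z|}\,|g_1(\xx)|^{q/2}\,b(\xx,\xx')\,|g_2(\xx')|^{q/2},\qquad b=\la t-t'-|x-x'|\ra^{-10}.
\]
By \eqref{layer}, both $\int b\,|g_2(\xx')|^qd\xx'$ and $\int b\,|g_1(\xx)|^qd\xx$ are bounded. Hence
\[
 \iint b\,|g_1(\xx)g_2(\xx')|^{\frac q2}|f_1(\xx)f_2(\xx')|
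 \le\Big(\iint b\,|g_2(\xx')|^q|f_1(\xx)|^2\Big)^{\frac12}\Big(\iint b\,|g_1(\xx)|^q|f_2(\xx')|^2\Big)^{\frac12}
\]
is $O(\|f_1\|_2\|f_2\|_2)$, and the norm on $L^2$ is again $O(e^{C|z|})$. Stein's interpolation theorem at $z=1$, followed by $\eps\to0$, proves \eqref{twoweight}.

By \eqref{equiv}, the adjoint of \eqref{twoweight} reads $\|\mathcal R^*(|g_1|^\nu f)\|_{S_1}\lesssim\|f\|_2$. Pairing with $G$ gives $\|\mathcal RG\|_{S_1}\lesssim\|G\|_{S_1'}$. Adding \eqref{twoweight} to its adjoint, with $|m|^2$ in place of $m$, gives $\|U(t)f\|_{S_1}\lesssim\|f\|_{L^2(\Rm^n)}$ by the $TT^*$ argument. These two bounds and Duhamel's formula yield \eqref{w1}.

Summing \eqref{w1} over $M\ge1$ with the factor $M^{-\theta/2}$ bounds $\|\phi_{>1/2}\|_Z$ as required in \eqref{w2}. In view of \eqref{strichartz}, it remains to bound $\|\phi_{>1/2}\|_q$ when $\phi[0]=0$. Given $f\in L^{q'}$, solve $\Box\psi=f$ with $\psi[T]=0$. Then $\iint\phi_{>1/2}f=\iint G\,\psi_{>1/2}$. Since $\|f\|_{S_1'}\le\|f\|_{q'}$, the time-reversed $Z$ bound and \eqref{strichartz} give $\|\psi_{>1/2}\|_{S_1}\lesssim\|f\|_{q'}$. This proves \eqref{w2}.
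\end{proof}

\section{A Logarithmic Inequality on Light Cones}

We now estimate a solution on one cone in terms of the size of its source on all cones. No global space-time norm appears, which is why the estimate remains useful over very long times.

\begin{theorem}\label{log}
Let $G\in C([0,T];L^2)$ have spatial Fourier support in $M/C_0\le|\xi|\le C_0M$. Extend $G$ by zero and let $h=\Box^{-1}G$ on $\Rm^{1+n}$. Then for all $\Lambda\ge1$
\begin{align}
 \|h\|_{B^q}&\lesssim M^{-\theta}\Lambda^{1-\theta}\|G\|_{B^{q'}}+e^{-\Lambda}M^{-\theta/2}\|h\|_\FF,\label{log1}\\
 \|h\|_\infty&\lesssim M^{n/q-\theta}\|G\|_{B^{q'}}.\label{log2}
\end{align}
The constants depend only on $C_0$.
\end{theorem}

\subsection{Preliminary Results on a Null Hyperplane}

In this subsection $g$ is a fixed function with $\hat g\in C_c^\infty(\Rm\setminus0)$, and $G$ is a Borel function such that
\begin{equation}\label{hyp}
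 \int_\Sigma|G|^{q'}d\alpha\,dy\le1\quad\hbox{whenever $\Sigma$ is a backward cone or a hyperplane $\beta={\rm const}$.}
\end{equation}
We study $H(\alpha,y)=\KK_gG(\alpha,0,y)$. We assume that this integral converges absolutely, with a bound that is polynomial in $y$ for each $\alpha$. Given $R\ge2$, write $H=H_1+H_2$, where $H_1$ comes from $\one_{|\beta|\le R}G$ and $H_2$ from $\one_{|\beta|>R}G$.

For $a>0$ let $V(a)$ be convolution in $(\beta,y)$ with $a^{-\rho}g(\beta-|y|^2/a)$. A Gaussian integral shows that its multiplier is $m(k)e^{ia|\eta|^2/(4k)}$, where $m(k)=(\pi/(ik))^\rho\hat g(k)$. By definition, $\KK_gG(\alpha)=\int_0^\infty V(a)G(\alpha-a)\,da$.

\begin{lemma}[Nearby sources]\label{near}
$\|H_1\|_q\lesssim(\log R)^{1-\theta}$.
\end{lemma}
\begin{proof}
By dominated convergence and Fatou's lemma we may assume that $G$ is bounded and compactly supported in $|\beta|\le R$. For $\eps>0$ let $\mathcal T_z$ be the multiplier $m(k)b_z$, where
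\[
 b_z=\Big(\eps+i\tau-\frac{i|\eta|^2}{4k}\Big)^{-z}
\]
and $\tau$ is dual to $\alpha$. For ${\rm Re}\,z>0$ we have $\mathcal T_zf(\alpha)=\Gamma(z)^{-1}\int_0^\infty a^{z-1}e^{-\eps a}V(a)f(\alpha-a)\,da$. As $m$ has compact support, $f\mapsto\mathcal T_zf|_{\beta=0}$ is an analytic family of bounded operators between $L^2$ spaces on the strip $0\le{\rm Re}\,z\le1/\theta$.

If ${\rm Re}\,z=1/\theta=\rho+1$, the kernel of $\mathcal T_z$ is $O(e^{C|z|}|g(s(\xx,\xx'))|)$. The level sets of $s(\xx,\cdot)$ in $\alpha'<\alpha$ are backward cones. Thus
\begin{equation}\label{end1}
 \big\|\mathcal T_zf|_{\beta=0}\big\|_\infty\lesssim e^{C|z|}\sup_{\Gamma\ \rm backward}\int_\Gamma|f|\,d\alpha\,dy .
\end{equation}

If ${\rm Re}\,z=0$, then $|b_z|\le e^{\pi|z|/2}$ and
\[
 \partial_kb_z=-z\Big(\frac1{k-k_0}-\frac1k\Big)b_z,\qquad k_0=\frac{i|\eta|^2}{4(\eps+i\tau)} .
\]
So $|\partial_k^j(mb_z)|\lesssim e^{C|z|}(1+|k-{\rm Re}\,k_0|^{-j})$ for $j\le2$, uniformly in $\eps,\tau,\eta$. It follows that
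\[
 \Big|\int e^{ik\beta}m(k)b_z\,dk\Big|\lesssim e^{C|z|}\la\beta\ra^{-1}.
\]
Indeed, for $|\beta|\ge1$ the part cut off by $\chi(\beta(k-{\rm Re}\,k_0))$ is estimated by the length of its support, and in the rest we integrate by parts twice. Plancherel's theorem in $(\alpha,y)$ now gives
\begin{equation}\label{end0}
 \big\|\mathcal T_zf|_{\beta=0}\big\|_2\lesssim e^{C|z|}\int\la\beta\ra^{-1}\|f(\cdot,\beta,\cdot)\|_{L^2(d\alpha\,dy)}\,d\beta .
\end{equation}

Let $\varphi(\alpha,y)$ be a simple function with $\|\varphi\|_{q'}=1$. Put $G_z=|G|^{q'(1+\theta z)/2}\,{\rm sgn}\,G$ and define $\varphi_z$ in the same way, so that $G_1=G$ and $\varphi_1=\varphi$. By \eqref{hyp}, \eqref{end1} and \eqref{end0}, the analytic function $\int\varphi_z\,(\mathcal T_zG_z)|_{\beta=0}\,d\alpha\,dy$ is $O(e^{C|z|}\log R)$ on ${\rm Re}\,z=0$ and $O(e^{C|z|})$ on ${\rm Re}\,z=1/\theta$. By the three lines theorem it is $O((\log R)^{1-\theta})$ at $z=1$. Finally let $\eps\to0$.
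\end{proof}

\begin{lemma}[Distant sources]\label{far}
Let $A_r=\chi(rD_y)$. Then $\|A_rH_2\|_\infty\lesssim R^{-1/q}r^{-\rho}$ for all $r>0$.
\end{lemma}
\begin{proof}
Replacing $G$ by $r^{\rho+2}G(r^2\alpha,\beta,ry)$ preserves \eqref{hyp} and replaces $H_2$ by $r^\rho H_2(r^2\alpha,ry)$. So let $r=1$. Let $\Phi_a$ be the kernel of $A_1V(a)$, and put $\tilde a=1+a$ and $\sigma=\beta-|y|^2/\tilde a$. Then $\Phi_a=V(\tilde a)\varphi$, where $\varphi$ is a fixed Schwartz function whose Fourier transform equals $\chi(\eta)e^{-i|\eta|^2/(4k)}$ for $k\in{\rm supp}\,m$. If $\tilde\varphi$ denotes its Fourier transform in $\beta$ alone, then
\[
 \Phi_a(\beta,y)=\frac{\tilde a^{-\rho}}{2\pi}\iint e^{ik\sigma+2iky'\cdot y/\tilde a}\Big[\hat g(k)e^{-ik|y'|^2/\tilde a}\tilde\varphi(k,y')\Big]dy'dk .
\]
For $\tilde a\ge1$ the bracket stays in a bounded set of Schwartz functions of $(k,ky')$, supported where $|k|\simeq1$. Hence
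\[
 |\Phi_a(\beta,y)|\lesssim\la\sigma\ra^{-10}w(a,y),\qquad w=\tilde a^{-\rho}\la y/\tilde a\ra^{-10}.
\]
Substituting $y=\tilde a\upsilon$ gives $w^q\,da\,dy=\tilde a^{-2}\la\upsilon\ra^{-10q}d\tilde a\,d\upsilon$. Therefore $\|w\|_q\lesssim1$, and the $L^q$ norm of $w$ on the set $|y|^2/\tilde a=\tilde a|\upsilon|^2>R/2$ is $O(R^{-1/q})$. Now
\[
 A_1H_2(\alpha_0,y_0)=\int_{a>0,\ |\beta|>R}\Phi_a(\beta,y)\,G(\alpha_0-a,-\beta,y_0-y)\,da\,d\beta\,dy .
\]
For fixed $\sigma$, the argument of $G$ lies on the backward cone with vertex $(\alpha_0+1,-\sigma,y_0)$. Moreover $|\beta|>R$ forces $|\sigma|>R/2$ or $|y|^2/\tilde a>R/2$. H\"older's inequality on each cone, \eqref{hyp} and integration in $\sigma$ give the bound $C(R^{-9}+R^{-1/q})$.
\end{proof}

\begin{lemma}\label{flat}
$\|H\|_q\lesssim(\log R)^{1-\theta}+R^{-\theta/q}\|\nabla_yH\|_2$.
\end{lemma}
\begin{proof}
By Lemma \ref{far}, $|A_rH_2|\le br^{-\rho}$ with $b=CR^{-1/q}$. For $\lambda>0$ choose $r=r(\lambda)$ so that $br^{-\rho}=\lambda$. Then
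\[
 \{|H|>3\lambda\}\subset\{|A_rH_1|>\lambda\}\cup\{|H-A_rH|>\lambda\}.
\]
The function $A_rH_1$ is dominated by the Hardy--Littlewood maximal function of $H_1$ in $y$. Using Chebyshev's inequality on the last set, and $\rho(q-2)=2$, we get
\[
 \|H\|_q^q\lesssim\|H_1\|_q^q+\int_0^\infty\lambda^{q-2}\|H-A_{r(\lambda)}H\|_2^2\frac{d\lambda}\lambda
 \lesssim\|H_1\|_q^q+b^{q-2}\int_0^\infty\|H-A_rH\|_2^2\frac{dr}{r^3}.
\]
The last integral is $O(\|\nabla_yH\|_2^2)$ by Plancherel's theorem. Take $q$-th roots, and apply Lemma \ref{near} and the inequality $x^{2/q}\le1+x$.
\end{proof}

\subsection{Proof of Theorem \ref{log}}

By scaling we assume $M=1$. The function $G$ is bounded, and $h$ is $C^1$ and bounded together with its first derivatives. By \eqref{kernel}, $h$ is the convolution of $G$ with a kernel of size $O(\la x\ra^{-\rho}\la t-|x|\ra^{-9})$. Since $\la x\ra^{-\rho}\in L^q(\Rm^n)$, H\"older's inequality on backward cones gives \eqref{log2}. Let $\mathcal N$ denote the right side of \eqref{log1}.

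\paragraph{One null direction} For a unit vector $\omega$ and $\hat\psi\in C_c^\infty(\Rm\setminus0)$ define
\[
 Q_\omega h=\int\psi(s)\,h\Big(t-\frac s2,x-\frac s2\omega\Big)ds,\qquad
 \|f\|_\omega^q=\sup_{\Gamma\ \rm backward}\int\big|f|_\Gamma\big|^q\Big(1+\omega\cdot\frac{x-x_0}{|x-x_0|}\Big)dx .
\]
We claim that
\begin{equation}\label{onedir}
 \|Q_\omega h\|_\omega\lesssim_\psi\mathcal N.
\end{equation}
By rotation and translation it suffices to treat $\omega=e_1$ and the cone $\Gamma=\{t=-|x|\}$. Then $Q_\omega$ is convolution in $\beta$, so $f:=Q_\omega h=\KK_gG$ with $g=\psi*g_0$ and $\hat g\in C_c^\infty(\Rm\setminus0)$. The integral converges absolutely with a polynomial bound, since $|g|\le|\psi|*g_0$ and $\Box^{-1}|G|=O(\la t\ra^2)$.

On $\Gamma$ we have $\alpha=-|x|-x_1$. Hence $d\alpha\,dy=(1+x_1/|x|)\,dx$, and the gradient in $y$ at fixed $\alpha$ is $(\partial_2,\dots,\partial_n)-\frac y{|x|+x_1}\partial_1$. Since $1+\frac{|y|^2}{(|x|+x_1)^2}=\frac{2|x|}{|x|+x_1}$, we find
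\begin{equation}\label{gradcone}
 \int_\Gamma\big|\nabla_y(f|_\Gamma)\big|^2d\alpha\,dy\le2\|f\|_\FF^2\lesssim\|h\|_\FF^2 .
\end{equation}

Now apply Lemma \ref{conformal} with $\OO=\{\alpha<0\}$, noting that $f|_\OO$ depends only on $G|_\OO$. Within $\kappa\OO$, the hyperplane $\beta^*=c$ is the image of the backward cone with vertex $(\alpha,\beta,y)=(0,c,0)$. Every backward cone that meets $\kappa\OO$ is there the image of a backward cone. Thus $G^\sharp/(2\|G\|_{B^{q'}})$ satisfies \eqref{hyp}. For $H=f^*|_{\beta^*=0}=\KK_gG^\sharp|_{\beta^*=0}$, a change of variables shows that $\|H\|_q^q=\int_\Gamma|f|^qd\alpha\,dy$, and that $\|\nabla_{y^*}H\|_2^2$ is the left side of \eqref{gradcone}. Lemma \ref{flat} with $R=e^{q\Lambda/\theta}$ gives \eqref{onedir}.

\paragraph{Partition of frequency space} Choose $\chi_1\in C_c^\infty(\{0<|\xi|<2C_0\})$ equal to $1$ on $1/C_0\le|\xi|\le C_0$. Let $\chi_0(\tau)=\chi(\tau/(4C_0))$, where $\tau$ is now dual to $t$. Then
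\[
 h=(\chi_0\chi_1)(D_{t,x})h+\Psi*G,\qquad \hat\Psi=\frac{(1-\chi_0(\tau))\chi_1(\xi)}{|\xi|^2-\tau^2}.
\]
All derivatives of $\hat\Psi$ are integrable, so $\Psi$ is bounded and rapidly decreasing. Therefore $\Psi*G$ is $O(\|G\|_{B^{q'}})$ in $B^{q'}$ and in $L^\infty$, and hence in $B^q$.

At each point of the compact support of $\chi_0\chi_1$ there are two different unit vectors $\omega$ with $\tau+\omega\cdot\xi\ne0$. So $\chi_0\chi_1$ is a finite sum of symbols $m_j\in C_c^\infty$ such that $m_j(D)=m_j(D)Q_\omega=m_j(D)Q_{\omega'}$, for some $\omega\ne\omega'$ and some $\psi$ depending on $j$. The sum of the weights in $\|\cdot\|_\omega$ and $\|\cdot\|_{\omega'}$ is bounded below, and both norms are translation invariant. Hence
\[
 \|m_j(D)h\|_{B^q}\lesssim\|m_j(D)Q_\omega h\|_\omega+\|m_j(D)Q_{\omega'}h\|_{\omega'}\lesssim\mathcal N
\]
by \eqref{onedir}. This proves \eqref{log1}.\qed

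\section{Global Existence}

The core of the paper is an exponential lower bound on the lifespan. Fix
\[
 \delta=1/100,\qquad K=64,\qquad c_*=1/(16K^4).
\]

\begin{proposition}\label{lifespan}
There are $\eps>0$ and $N_0$ with the following property. If $N\ge N_0$ is dyadic and $u[0]\in\HH$ satisfies
\begin{equation}\label{data}
 \|u_{>N}[0]\|_\HH\le\eps,\qquad \|u_M[0]\|_\HH\le\eps N^{-1/2}\max\Big\{\frac MN,\frac NM\Big\}^\delta\quad\hbox{for all }M\in2^{\mathbb Z},
\end{equation}
then $T_+\ge e^{c_*N}$.
\end{proposition}

Before the proof we show that this is enough.

\begin{theorem}\label{global}
Every solution of \eqref{CP} with data in $\HH$ is global.
\end{theorem}
\begin{proof}
Let $c_j=\sup_{i\in\mathbb Z}2^{-\delta|i-j|}\|P_{2^i}u[0]\|_\HH$. Then $\sum_jc_j^2\lesssim\|u[0]\|_\HH^2$. Since $\sum1/j$ diverges, $jc_j^2\to0$ along some sequence $j\to+\infty$. For such $j$ choose a dyadic $N$ with $j\le c_*N<2j$, and let $\lambda=2^j/N$. The solution $u^\lambda$ of \eqref{dilation} satisfies
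\[
 \|P_Mu^\lambda[0]\|_\HH\le c_j\max\{M/N,N/M\}^\delta,\qquad \|P_{>N}u^\lambda[0]\|_\HH=\|P_{>2^j}u[0]\|_\HH .
\]
So it obeys \eqref{data} for large $j$ in the sequence. Hence $T_+(u)\ge e^{c_*N}/\lambda\ge(e/2)^j$, and $T_+=\infty$. Negative times follow by time reversal.
\end{proof}

The rest of this section proves Proposition \ref{lifespan}. We first choose $\eps$ small and then $N_0$ large in terms of $\eps$. Implicit constants are independent of $\eps$, $N$ and $T$.

\subsection{Decomposition of the Solution}

Let $v=u_{\le N}$ and $\mu=N/K^3$. Bernstein's inequality and \eqref{data} give
\begin{equation}\label{initial}
 E_1(v;0)\lesssim\eps^2,\qquad \|u_{>1}[0]\|_\HH\lesssim\eps .
\end{equation}
Here we used $\|u_M(0)\|_{L^q}\lesssim M^{1/q}\|u_M[0]\|_\HH$ and $\delta<1/q$.

Define $h$, the part of the high frequencies generated by $u_{\le1}$, by
\begin{equation}\label{eqh}
 \Box h=-(P_{\le\mu}-P_{\le1})F(u_{\le1}+h),\qquad h[0]=0 .
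\end{equation}
This is an ordinary differential equation in the space of $L^2$ functions with Fourier support in $1\le|\xi|\le2\mu$. It is locally Lipschitz, because $u_{\le1}\in C_tL_x^{2p}$. By \eqref{strichartz}, its solution continues within $[0,T_+)$ as long as $\|u_{\le1}+h\|_q$ stays finite. Put
\[
 w=u_{\le1}+h,\qquad d=u-w=u_{>1}-h.
\]
Then $d$ has Fourier support in $|\xi|\ge1$, we have $u_M=d_M$ for $M\ge4\mu$, and
\begin{equation}\label{eqd}
 \Box d=-P_{>1}\big(F(u)-F(w)\big)-P_{>\mu}F(w),\qquad d[0]=u_{>1}[0].
\end{equation}

Let $\Pi_\kk$, $\kk\in\mathbb Z^n$, be the spatial multipliers of a partition of unity formed by the integer translates of a smooth function supported in $[-1,1]^n$. Their kernels are bounded in $L^1$ uniformly in $\kk$. From now on all norms are taken on $[0,T]\times\Rm^n$, where $T<\min\{T_+,e^{c_*N}\}$ and $h$ exists on $[0,T]$. Our bootstrap assumption is
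\begin{equation}\label{boot}
 \EE_1(v;T)\le\eps,\qquad \|d\|_q\le\eps^{1/q},\qquad \sum_\kk e^{|\kk|}\|\Pi_\kk h\|_{B^q}\le\eps^{1/q}.
\end{equation}
The sum has finitely many terms. By Lemma \ref{flux} and \eqref{trace} the three quantities are continuous in $T$, and the inequalities are strict at $T=0$. We will show that \eqref{boot} implies its strict form.

Since $u=v+P_{>N}d$ and $w=u-d$, the assumption gives at once
\begin{equation}\label{basic}
 \|v\|_X+\|u\|_{W_1}+\|w\|_{W_1}\lesssim\eps^{1/q},\qquad \|u\|_q+\|w\|_q\lesssim(1+T)^{1/q}.
\end{equation}
The function $\Pi_\kk(\Pi_{\kk_1}w\cdots\Pi_{\kk_p}w)$ vanishes unless $|\kk-\kk_1-\dots-\kk_p|\lesssim1$. So H\"older's inequality on each cone gives
\begin{equation}\label{algebra}
 \sum_\kk e^{|\kk|}\|\Pi_\kk\Box h\|_{B^{q'}}\lesssim\Big(\sum_\kk e^{|\kk|}\|\Pi_\kk w\|_{B^q}\Big)^p\lesssim\eps^{p/q}.
\end{equation}

\subsection{Estimates on $d$ and $h$}

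\begin{lemma}\label{lemd}
Under \eqref{boot} we have
\[
 \|d\|_{S_1}+\|\Box d\|_{S_1'}+\sup_{M\ge1}\big(\|d_M\|_{S_M}+M^{-1}\|\partial_td_M\|_{S_M}\big)\lesssim\eps .
\]
\end{lemma}
\begin{proof}
We start with the last term of \eqref{eqd}. The function $\Pi_\kk h$ has Fourier support in $|\xi|\simeq\la\kk\ra$. Thus \eqref{log2} and \eqref{algebra} give $\|\Pi_\kk h\|_\infty\lesssim\la\kk\ra e^{-|\kk|}$, and so
\[
 \|h_{>\mu/K}\|_\infty\lesssim e^{-\mu/(2K)}=e^{-8c_*N}.
\]
By \eqref{strichartz} and \eqref{basic}, $\|h\|_2\lesssim T^{1/2}\|w\|_q^p\lesssim(1+T)^{3/2}$. Interpolation and $\theta\ge1/2$ yield $\|h_{>\mu/K}\|_q\lesssim(1+T)e^{-4c_*N}$. Now $w_{>\mu/K}=h_{>\mu/K}$ and $P_{>\mu}F(w_{\le\mu/K})=0$. Since $T\le e^{c_*N}$,
\[
 \|P_{>\mu}F(w)\|_{q'}\lesssim\|w\|_q^{p-1}\|h_{>\mu/K}\|_q\lesssim(1+T)^2e^{-4c_*N}\lesssim e^{-2c_*N}\le\eps .
\]
By \eqref{holder} and \eqref{basic}, $\|F(u)-F(w)\|_{S_1'}\lesssim\eps^\theta\|d\|_{S_1}$. Therefore $\|\Box d\|_{S_1'}\lesssim\eps+\eps^\theta\|d\|_{S_1}$, and \eqref{w2} with \eqref{initial} gives the same bound for $\|d\|_{S_1}$. This norm is finite by \eqref{w2}, because $\Box d\in L^{q'}$. Hence the last term can be absorbed. The dyadic bounds then follow from \eqref{w1}.
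\end{proof}

\begin{lemma}\label{lemh}
Under \eqref{boot} we have $\sum_\kk e^{|\kk|}\|\Pi_\kk h\|_{B^q}\lesssim\eps^{1/2}$.
\end{lemma}
\begin{proof}
Only $|\kk|\le2\mu+2$ matters, and then $\Pi_\kk h=\Pi_\kk P_{>1}v-\Pi_\kk d$. By translation invariance, $\EE_0(\Pi_\kk P_{>1}v;T)\lesssim\eps$. By Lemmas \ref{flux} and \ref{lemd},
\[
 \EE_0(\Pi_\kk d;T)\lesssim\la\kk\ra\|d[0]\|_\HH^2+\|\partial_t\Pi_\kk d\|_{S_1}\|\Box d\|_{S_1'}\lesssim\la\kk\ra\eps^2 .
\]
Let $h^\kk=\Box^{-1}(\one_{[0,T]}\Pi_\kk\Box h)$. It vanishes for $t<0$ and equals $\Pi_\kk h$ on $[0,T]$. For $t>T$ it solves the linear homogeneous equation, so its flux there is bounded by its energy at time $T$. Thus $\|h^\kk\|_\FF^2\lesssim\la\kk\ra\eps$. We apply \eqref{log1} with $M=\la\kk\ra$ and $\Lambda=2\la\kk\ra$:
\[
 \|\Pi_\kk h\|_{B^q}\lesssim\la\kk\ra^{1-2\theta}\|\Pi_\kk\Box h\|_{B^{q'}}+e^{-2|\kk|}\la\kk\ra^{1/2}\eps^{1/2}.
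\]
Since $1-2\theta\le0$ and $p/q>1/2$, the lemma follows from \eqref{algebra}.
\end{proof}

\subsection{Estimates on the High Frequencies}

Let $a_M=\|u_M\|_{S_M}+M^{-1}\|\partial_tu_M\|_{S_M}$. Lemma \ref{lemd} gives $a_M\lesssim\eps$ for $M\ge4\mu$. We improve this to the size allowed by \eqref{data}. For dyadic $L>N/K$ write
\[
 F(u_{\le L})-F(u_{\le L/2})=F_L^1+F_L^2,\qquad F_L^1=p\,u_L\,u_{\le L/K}^{p-1}.
\]
The Fourier support of $F_L^1$ lies in $L/4\le|\xi|\le4L$, and that of $F_L^2$ in $|\xi|\le2pL$. Moreover
\[
 |F_L^2|\lesssim|u_L|\,\sigma_L\,(|u_{\le L/K}|+\sigma_L)^{p-2},\qquad \sigma_L=\sum_{L/K<L'\le L}|u_{L'}| .
\]
Put $b_L=\big\||u_{\le L/K}|+\sigma_L\big\|_{W_L}$. By \eqref{basic}, $b_L\lesssim\eps^{1/q}$. By \eqref{holder}, for any function $f$,
\begin{equation}\label{para}
 \Big|\iint fF_L^1\Big|\lesssim\|f_{>L/8}\|_{S_L}\,a_L\,b_L^{p-1},\qquad
 \Big|\iint fF_L^2\Big|\lesssim\|f\|_{W_L}\,a_L\sum_{L/K<L'\le L}a_{L'} .
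\end{equation}

\begin{lemma}\label{envelope}
Under \eqref{boot}, for $M\ge N/K^2$ and $L>N/K$,
\[
 a_M\lesssim N^{-1/2}(M/N)^\delta,\qquad b_L\lesssim N^{-1/q}(L/N)^\delta .
\]
\end{lemma}
\begin{proof}
For these $M$ we have $P_MF(u_{\le2\mu})=0$. Hence, with convergence in $L^{q'}$,
\[
 P_MF(u)=P_M\big(F(v)-F(u_{\le2\mu})\big)+\sum_{L>N,\ L\ge M/K}P_M(F_L^1+F_L^2).
\]
Both $v$ and $u_{\le2\mu}=P_{\le2\mu}v$ are $O(N^{-1/q})$ in $W_N$. Their difference consists of boundedly many pieces $u_L$ with $4\mu\le L\le N$, so it is $O(1)$ in $S_N$. By \eqref{holder}, the first term is $O(N^{-\theta})$ in $S_N'$, and hence $O(N^{-1/2})$ in $S_M'$.

Next, $P_MF_L^1$ vanishes unless $L\simeq M$, and then its $S_M'$ norm is $O(\eps^\theta a_L)$ by \eqref{para}. By \eqref{para} and \eqref{lowW}, $\|P_MF_L^2\|_{S_M'}\lesssim\eps(M/L)^{1/q}a_L$. Thus \eqref{w1} and \eqref{data} give
\[
 a_M\lesssim N^{-1/2}(M/N)^\delta+\eps^\theta\sum_{L>N,\ L\ge M/K}(M/L)^{1/q}a_L .
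\]
The supremum of $(N/M)^\delta a_M$ over $M\ge N/K^2$ is finite, and $\delta<1/q$. So the sum can be absorbed, which proves the first bound. The second follows from $b_L\lesssim L^{-1/q}\|v\|_X+\sum_{N/K^2\le M\le L}a_M$.
\end{proof}

\subsection{Almost Conservation of the Energy}

\begin{lemma}\label{lemE}
Under \eqref{boot} we have $\EE_1(v;T)\lesssim\eps^2+N^{-1/6}$.
\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{vt}
 \|\partial_tv\|_X\lesssim N .
\end{equation}
On a cone, $|\partial_tv|\le|\nabla v|+|\nabla(v|_\Gamma)|$. The first term is controlled by $\|\nabla v\|_X\lesssim N\|v\|_X$. The second is $O(1)$ in $L^2$ by \eqref{boot} and $O(N^{n/2})$ in $L^\infty$ by Bernstein's inequality. So it is $O(N^{n\theta/2})$ in $L^q$, and $n\theta/2<1$.

Since $P_{>N}F(u_{\le N/K})=0$, the function $v$ solves
\[
 \Box v+F(v)=F(v)-P_{\le N}F(u)=\sum_{L>N/K}Q_L(F_L^1+F_L^2),
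\]
where $Q_L=P_{>N}$ for $L\le N$ and $Q_L=-P_{\le N}$ for $L>N$. Let $\Omega$ be as in Lemma \ref{flux} and $f=\one_\Omega\partial_tv$. We claim that
\begin{equation}\label{test}
 \|f\|_{W_L}+\|f_{>L/8}\|_{S_L}\lesssim NL^{-1/q},\qquad L>N/K .
\end{equation}
The first norm is bounded by \eqref{vt}. For the second, split $\partial_tv=f_1+f_2$, where
\[
 f_1=\partial_tu_{\le\min\{N,L/K\}},\qquad f_2=\sum_{L/K<M\le N}\partial_tu_M .
\]
The term $f_2$ is present only when $L\simeq N$. Then $\|\one_\Omega f_2\|_{S_L}\lesssim N^{1/2}$ by Lemma \ref{envelope}, which is acceptable. For $f_1$, the Fourier supports give
\[
 P_{>L/8}(\one_\Omega f_1)=P_{>L/8}\big(f_1\,P_{>L/K}\one_\Omega\big).
\]
If $\Omega$ is a time slab, then $P_{>L/K}\one_\Omega=0$. If $\Omega$ is the region below a cone $\Gamma$, then $\one_\Omega(t,\cdot)$ is constant on the ball of radius $|s_\Gamma(t,x)|$ about $x$. Hence $|P_{>L/K}\one_\Omega|\lesssim\la Ls_\Gamma\ra^{-10}$, and \eqref{test} follows from \eqref{nearS} and \eqref{vt}.

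The bound \eqref{test} also holds for $Q_Lf$. We insert it in \eqref{para} and use Lemma \ref{envelope}:
\begin{align*}
 \Big|\iint Q_Lf\,F_L^1\Big|&\lesssim NL^{-1/q}\,N^{-1/2}N^{-\theta}(L/N)^{p\delta}=N^{-\theta/2}(L/N)^{p\delta-1/q},\\
 \Big|\iint Q_Lf\,F_L^2\Big|&\lesssim NL^{-1/q}\,N^{-1}(L/N)^{2\delta}=N^{-1/q}(L/N)^{2\delta-1/q}.
\end{align*}
As $p\delta<1/q$, the sum over $L>N/K$ is $O(N^{-1/6})$. Lemma \ref{flux} and \eqref{initial} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lifespan}]
For $\eps$ small and $N\ge N_0(\eps)$, Lemmas \ref{lemE}, \ref{lemd} and \ref{lemh} make the three inequalities of \eqref{boot} strict. By continuity and \eqref{basic}, $h$ exists and \eqref{boot} holds for all $T<\min\{T_+,e^{c_*N}\}$. If $T_+<e^{c_*N}$, then \eqref{basic} gives $u\in L^q([0,T_+)\times\Rm^n)$, contradicting the local theory.
\end{proof}

\section{Scattering Results}

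\subsection{Proof of Scattering}

\begin{proposition}\label{scatter}
Every solution of \eqref{CP} with data in $\HH$ belongs to $L^q(\Rm\times\Rm^n)$.
\end{proposition}
\begin{proof}
It suffices to consider positive times. Let $\phi$ be the free wave with the same data as $u$.

\paragraph{The exterior region} The values of $u$ in $\mathcal D_R=\{t\ge0,\ |x|>t+R\}$ depend only on $\phi$ and $F(u)$ in $\mathcal D_R$. So $z(T)=\|u\|_{L^q(\mathcal D_R\cap\{t<T\})}$ satisfies $z\le\|\phi\|_{L^q(\mathcal D_R)}+Cz^p$. For large $R$, a continuity argument gives $u\in L^q(\mathcal D_R)$. We rescale so that $R=1$ and move the initial time to $t=4$. Thus $u$ is in $L^q$ on $\{t\ge4,\ t-|x|<3\}$. Let
\[
 \UU=\Big\{t>2+\sqrt{4+|x|^2}\Big\}=\big\{t>0,\ t^2-|x|^2>4t\big\}\subset\{t>4\}.
\]
A point outside $\UU$ has $t-|x|<3$ if $|x|>2$, and $t<5$ otherwise. By Theorem \ref{global}, the function $G=\one_{\{t>4\}\setminus\UU}F(u)$ therefore belongs to $L^{q'}$.

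\paragraph{The interior region} The set $\UU$ contains the future of each of its points, and $G$ vanishes on it. Hence $\Box^{-1}G$ agrees on $\UU$ with $\int_\Rm|D|^{-1}\sin((t-s)|D|)G(s)\,ds$, which is a free wave by \eqref{strichartz}. So there is a free wave $\phi_1$ such that
\[
 u=\phi_1-\Box^{-1}(\one_\UU F(u))\qquad\hbox{on }\UU .
\]
Apply $\kappa$ on $\{\alpha>0\}$, and then the same map with the roles of $\alpha$ and $\beta$ exchanged. On $\{t>|x|\}$ the composition is the inversion
\[
 (t,x)\mapsto\frac{(-t,x)}{t^2-|x|^2},
\]
and it sends $\UU$ onto the bounded region $\UU'=\{-1/4<t<-|x|\}$. By Lemma \ref{conformal}, the transform $\tilde u$ of $u$ satisfies
\[
 \tilde u=\phi_2-\Box^{-1}(\one_{\UU'}F(\tilde u))\quad\hbox{on }\UU',\qquad \|\tilde u\|_{L^q(\UU')}=\|u\|_{L^q(\UU)},
\]
for some free wave $\phi_2$.

By Theorem \ref{global} there is a global solution $U$ of the nonlinear equation with $U[-1/4]=\phi_2[-1/4]$. Let $\mathcal D$ be the solid backward cone of a point of $\UU'$, truncated at $t=-1/4$. Its preimage in $\UU$ is bounded, so $\tilde u\in L^q(\mathcal D)$. By finite speed of propagation, $\tilde u$ and $U$ solve the same integral equation on $\mathcal D$. The proof of Lemma \ref{perturb}, restricted to $\mathcal D$, shows that they agree there. Thus $\tilde u=U$ on $\UU'$. Since $U\in L^q([-1/4,0]\times\Rm^n)$, we conclude that $u\in L^q(\UU)$.
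\end{proof}

\subsection{Further Improvement: the Uniform Bound}

Let $\mathcal G$ be the group generated by space-time translations, the dilations \eqref{dilation} and the Lorentz transformations that preserve the direction of time. It preserves $\|u\|_q$, the $\HH$ norm of free waves, and the form of the equation
\begin{equation}\label{half}
 u=\phi-\Box^{-1}(\one_\OO F(u)).
\end{equation}
Since $\mathcal G$ moves the initial surface, we let $\OO$ range over the family
\[
 \mathfrak O=\big\{\{t>\xi\cdot x+b\}:\ |\xi|\le1,\ b\in[-\infty,\infty]\big\}.
\]
This family is invariant under $\mathcal G$. Every sequence in it has a subsequence whose indicator functions converge almost everywhere to that of a member.

\begin{lemma}\label{goursat}
For every free wave $\phi$ and $\OO\in\mathfrak O$, equation \eqref{half} has a unique solution $u(\phi,\OO)\in L^q(\Rm^{1+n})$.
\end{lemma}
\begin{proof}
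Uniqueness follows from Lemma \ref{perturb}. The case $\OO=\emptyset$ is trivial. If $|\xi|<1$ and $b$ is finite, an element of $\mathcal G$ takes $\OO$ to $\{t>0\}$, and Proposition \ref{scatter} applies. If $\OO=\Rm^{1+n}$, we solve by contraction on a time interval $(-\infty,t_1]$ where $\phi$ is small in $L^q$, and continue by Proposition \ref{scatter}.

In the remaining case we may assume $\OO=\{\alpha>0\}$. Extend $\phi^*$ to a free wave by Lemma \ref{conformal}(c). By causality, the restriction of $u(\phi^*,\Rm^{1+n})$ to $\kappa\OO=\{\alpha<0\}$ solves the integral equation there. Its pull-back to $\OO$, extended by $\phi$ outside $\OO$, solves \eqref{half}.
\end{proof}

We need one fact about free waves. It is the existence of a nonzero profile in the decomposition of Ramos \cite{Ra}, which holds in all dimensions $n\ge2$.

\begin{theorem}[Ramos]\label{ramos}
Let $\phi_m$ be free waves with $\sup_m\|\phi_m\|_\HH<\infty$ and $\inf_m\|\phi_m\|_q>0$. Then there are $g_m\in\mathcal G$ such that a subsequence of $g_m\phi_m$ converges weakly in $\HH$ to a nonzero free wave.
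\end{theorem}

\begin{proposition}\label{uniform}
$\mathcal L(A)=\sup\{\|u(\phi,\OO)\|_q:\|\phi\|_\HH^2\le A,\ \OO\in\mathfrak O\}$ is finite for all $A$.
\end{proposition}
\begin{proof}
By Lemma \ref{perturb} with $w=0$, the solution is small whenever $\|\phi\|_q$ is small. So $A_c=\sup\{A:\mathcal L(A)<\infty\}$ is positive. Suppose that it is finite. Then there are $\phi_m,\OO_m$ with $\|\phi_m\|_\HH^2\le A_c+1/m$ and $\|u(\phi_m,\OO_m)\|_q\to\infty$. In particular $\|\phi_m\|_q$ stays away from zero. By Theorem \ref{ramos}, after applying elements of $\mathcal G$ and passing to a subsequence,
\[
 \phi_m\rightharpoonup\phi\ne0,\qquad \one_{\OO_m}\to\one_\OO\ \hbox{ a.e.},\qquad \OO\in\mathfrak O .
\]
Let $u=u(\phi,\OO)$ and $w_m=u(\phi_m-\phi,\OO_m)$. Since $\limsup\|\phi_m-\phi\|_\HH^2\le A_c-\|\phi\|_\HH^2<A_c$, the sequence $w_m$ is bounded in $L^q$.

By \eqref{strichartz}, $w_m[t]$ is bounded in $\HH$ uniformly in $m$ and $t$. Hence $w_m$ is precompact in $L^2_{\rm loc}(\Rm^{1+n})$, and we may assume that $w_m\to w$ almost everywhere. Passing to weak limits in \eqref{half} gives $w=u(0,\OO)=0$. It follows that $|w_m|^r\rightharpoonup0$ in $L^{q/r}$ for $0<r<q$. Therefore
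\[
 \big|\one_{\OO_m}F(u+w_m)-\one_\OO F(u)-\one_{\OO_m}F(w_m)\big|
 \lesssim|\one_{\OO_m}-\one_\OO||u|^p+|u|^{p-1}|w_m|+|u||w_m|^{p-1}
\]
tends to zero in $L^{q'}$. By \eqref{strichartz} and Lemma \ref{perturb}, $u(\phi_m,\OO_m)-(u+w_m)\to0$ in $L^q$. This contradicts $\|u(\phi_m,\OO_m)\|_q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Global existence is Theorem \ref{global}. Proposition \ref{uniform} with $\OO=\{t>0\}$, together with time reversal, bounds $\|u\|_q$ in terms of the norm of the data. The bound on $\|u[t]\|_\HH$ and part (II) then follow from \eqref{strichartz}.

A solution in $L^q(\Rm^{1+n})$ scatters to $\phi^-$ as $t\to-\infty$ exactly when it equals $u(\phi^-,\Rm^{1+n})$. So $u[0]\mapsto\phi^-[0]$ is a bijection by Lemma \ref{goursat}. By Lemma \ref{perturb} and Proposition \ref{uniform}, $u\in L^q$ is a Lipschitz function of $u[0]$ on bounded sets, and also of $\phi^-$. The same is then true of $u[0]-\phi^-[0]=-(\Box^{-1}F(u))[0]$, by \eqref{strichartz}. This proves (III) for $\phi^-$, and time reversal gives it for $\phi^+$.
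\end{proof}

\end{document}
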